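# Double Scaling Limit in the Focusing Nonlinear Schrödinger Equation: Tritronquée Asymptotics without Integrability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the semiclassical focusing nonlinear Schrödinger equation with a general analytic nonlinearity. We show that near a generic gradient catastrophe the solution is described by the tritronquée solution to the Painlevé I equation, up to the time of the first pole. This proves the conjecture of Dubrovin, Grava, Klein, and Moro for periodic analytic data satisfying a strip condition. For every power nonlinearity this condition holds on a nonempty open set of data. The proof does not use inverse scattering.

## 1. Introduction

The subject of this paper is the limit $\epsilon\to0$ in the Cauchy problem
$$
i\epsilon\psi_t+\frac{\epsilon^2}{2}\psi_{xx}+g(|\psi|^2)\psi=0,\qquad 
\psi(x,t_0)=\sqrt{\rho_{\rm in}(x)}\,\exp\Big(\frac i\epsilon\int_0^x v_{\rm in}\Big). \tag{1.1}
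$$
Here $g$ is real analytic on $(0,\infty)$ and $g'>0$. The functions $\rho_{\rm in}>0$ and $v_{\rm in}$ are real analytic, $2\pi$-periodic, and independent of $\epsilon$. The cubic equation, $g(\rho)=\rho$, is integrable, but for general $g$ no Lax pair is available.

*Riemann invariants.* Put $\rho=|\psi|^2$, $v=\epsilon\,\mathrm{Im}(\psi_x/\psi)$, and
$$
c=\sqrt{\rho g'(\rho)},\quad Q=\int\frac{c\,d\rho}{\rho},\quad r=Q+iv,\quad s=Q-iv,\quad \lambda=v-ic,\quad\mu=v+ic. \tag{1.2}
$$
As long as $\psi\ne0$, equation (1.1) is equivalent to the following system for $u=(r,s)$:
$$
r_t+\lambda r_x=iN,\qquad s_t+\mu s_x=-iN;\qquad N=-\frac\epsilon2y_{xx}+yy_x,\quad y=-\frac{\epsilon Q_x}{2c}. \tag{1.3}
$$
For complex $x$ we write $f^*(x)=\overline{f(\bar x)}$, and we call $u$ symmetric if $s=r^*$. Let $u^0$ be the solution, with the same initial data, of the elliptic system
$$
r_t+\lambda r_x=0,\qquad s_t+\mu s_x=0. \tag{1.4}
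$$

*Gradient catastrophe.* The generic singularity of (1.4) is the elliptic umbilic [DGK], [DGKM]. By shifts and a Galilean transformation we place it at $x=t=0$, with $v=0$ there. Thus $t_0<0$. Let $u_c=(r_c,s_c)$, $\rho_c$, and $c_0$ be the values of $u^0$, $\rho$, and $c$ at this point. The precise assumption is as follows.

**(G)** *The solution $u^0$ is continuous on $(\mathbb R/2\pi\mathbb Z)\times[t_0,0]$ and real analytic there, except at $(0,0)$. Near this point $x=X(u^0)$ and $t=T(u^0)$, where $X,T$ are holomorphic near $u_c$, real for $s=\bar r$, and*
$$
X_s=\lambda T_s,\quad X_r=\mu T_r;\qquad T_r(u_c)=0,\quad T_{rr}(u_c)\ne0. \tag{1.5}
$$

It follows (see Appendix A) that
$$
r^0=r_c-K\sqrt{ix-c_0t}+O(|x|+|t|),\qquad K^{-2}=-c_0T_{rr}(u_c). \tag{1.6}
$$
All roots are principal, so (1.6) fixes the sign of $K$. We also put
$$
\gamma=\frac14\Big(3+\frac{\rho_cg''(\rho_c)}{g'(\rho_c)}\Big),\qquad\text{so that}\quad \lambda_r(u_c)=-i\gamma,\quad\lambda_s(u_c)=i(1-\gamma). \tag{1.7}
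$$

*Tritronquée solution.* The Painlevé I equation $\Omega''=6\Omega^2-\xi$ has a unique solution such that
$$
\Omega(\xi)=-\sqrt{\xi/6}+O(\xi^{-2}),\qquad\xi\to\infty, \tag{1.8}
$$
in every closed subsector of $|\arg\xi|<4\pi/5$ (see [JK], [Kap]). It has no poles in this sector or at $\xi=0$ [CHT].

Dubrovin, Grava, and Klein [DGK] conjectured that for the cubic equation, dispersion replaces the square root in (1.6) by $\Omega$. The Main Conjecture of Dubrovin, Grava, Klein, and Moro [DGKM] extends this to nonintegrable equations, (1.1) being the principal example. It has three parts: the solution exists slightly beyond the catastrophe, it converges to $u^0$ before the catastrophe, and near the catastrophe it is described by $\Omega$.

*Strip condition.* The Cauchy problem for (1.4) is ill posed, and it is solved in a complex strip that shrinks with time. We assume that such a strip lasts until the catastrophe. Fix a simply connected domain $\mathcal G\subset\mathbb C\setminus\{0\}$, symmetric about the real axis and containing $(0,\infty)$, in which $g$ is holomorphic and $g'\neq0$.

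**(S)** *There are $\nu>0$ and a $C^1$ function $h>0$ on $[t_0,0)$ such that $u^0$ is holomorphic near the set $\{|\mathrm{Im}\,x|\le h(t),\ t_0\le t<0\}$, with $\rho\in\mathcal G$, and*
$$
\mathrm{Im}\,\lambda,\ \mathrm{Im}\,\mu\ \ge\ \dot h(t)+\nu|t|\qquad\text{on the line}\quad \mathrm{Im}\,x=h(t). \tag{1.9}
$$

In other words, complex characteristics may leave the strip but may not enter it. The condition involves only $u^0$.

*Formulation of the main result.* We will see that (G) and (S) imply $\gamma\ne0$ and $|\arg\gamma K|\le\pi/4$. Define
$$
B=(8/3)^{1/5}(c_0\gamma K)^{2/5},\qquad A=\frac{3B^2}{2c_0\gamma}. \tag{1.10}
$$
Let $L_*$ be the least $L$ for which the line $\{B(i\chi-c_0L):\chi\in\mathbb R\}$ contains a pole of $\Omega$. Since $|\arg B|\le\pi/10$, we have $L_*>0$.

**Theorem 1.1.** *Assume (G) and (S). Let $0<L_0<L_*$ and $M>0$. Then for all small $\epsilon$:*

*(i) The solution to (1.1) exists, is analytic in $x$, and has no zeros for $t_0\le t\le L_0\epsilon^{4/5}$.*

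*(ii) $u=u^0+O(\epsilon^{2/5})$, uniformly for real $x$ and $t_0\le t\le0$.*

*(iii) Uniformly for real $|x|\le M\epsilon^{4/5}$ and $-M\epsilon^{4/5}\le t\le L_0\epsilon^{4/5}$,*
$$
Q+iv=r_c+\epsilon^{2/5}A\,\Omega\Big(B\,\frac{ix-c_0t}{\epsilon^{4/5}}\Big)+O(\epsilon^{3/5}). \tag{1.11}
$$

The next theorem supplies data to which Theorem 1.1 applies.

**Theorem 1.2.** *(a) Assume (G), and let $c<c_0$ at $t=0$ for $x\notin2\pi\mathbb Z$. Assume that either $\frac12<\gamma\le1$ and $|\arg K|<\frac\pi4$, or $\gamma>1$ and $|\arg K|<\frac\pi8$. Then (S) holds for every initial time close enough to $0$.*

*(b) Let $(\rho g')'>0$ at some point, as is the case for $g=\rho^p$, $p>0$. Then for some $H>0$, conditions (G) and (S) hold on a nonempty open set of data, in the sup norm on $|\mathrm{Im}\,x|<H$.*

*(c) For the quintic equation, $g=\rho^2/2$, conditions (G) and (S) hold for the data*
$$
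\psi=\sqrt{1+a\cos x}\;e^{ia\cos x/\epsilon},\qquad0<a<e^{-2}.
$$
*The catastrophe occurs after the time $t_c$ given by $at_ce^{t_c+1}=1$, and $\gamma=1$, $c_0=1+1/t_c$, $K=\sqrt2/t_c$.*

*Remark.* The closest earlier result is that of Bertola and Tovbis [BT]. They obtained the tritronquée asymptotics for the cubic equation, for a class of decaying data, by the Riemann–Hilbert method, and they also described the spikes at the poles of $\Omega$. Lu and Miller [LM] treated the sine-Gordon equation. The hyperbolic counterpart, due to Dubrovin [Dub], was proved for KdV by Claeys and Grava [CG]. All these proofs rest on integrability. For general $g$, convergence to $u^0$ for analytic data was known on a short time interval [Ger], [Tho]. We know of no earlier result that reaches an elliptic umbilic point for a nonintegrable equation.

For the quintic equation, [DGKM] also predicts that blow-up follows the catastrophe after a time of order $\epsilon^{4/5}$, fixed by the first pole. Part (i) proves the lower bound in this prediction for our data.

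*Remark.* We do not prove the conjecture for all generic data. Condition (S) is a real restriction, and decaying data are not covered. Some restriction appears to be needed, since for $|\arg\gamma K|>3\pi/4$ the half-plane $t<0$ in (1.11) no longer fits into the pole-free sector. Also, we stop at the first pole, and our error term is weaker than the $O(\epsilon^{4/5})$ predicted in [DGK].

*Remark.* Our scheme comes from the work of Bleher and Its [BI] on the critical quartic matrix model. There a formal scaling argument selects a Painlevé function. This function, composed with an analytic change of variable, gives an approximate solution in a neighborhood of fixed size, and a well-posedness estimate justifies it afterwards. In [BI] the estimate is that of a Riemann–Hilbert problem. Here it is an energy inequality on a complex line that follows a branch point of $u^0$.

Several other ingredients are known. Complex branch points of elliptic systems were tracked in [CEHL]. The extended system (6.1) is of the type used in [BDD]. High order approximations were used to overcome a crude energy estimate in [Gre], and matched expansions at shock formation are justified for viscous systems in [ACG].

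*Plan of the paper.* Section 2 derives (1.11) formally. Section 3 describes $u^0$ in the complex strip. The approximate solution is built in Section 4 and improved in Section 5. Section 6 contains the energy inequality, and Section 7 the proof of Theorem 1.1. Proposition 3.1 and Theorem 1.2 are proved in the appendices.

## 2. Formal Painlevé I Asymptotics at the Branch Point

Throughout the paper,
$$
\delta=\epsilon^{2/5},\qquad\tau=-t,\qquad\sigma=\tau+\delta .
$$
For small $\tau>0$ the function $r^0$ has a square root branch point $x_*(t)$ in the upper half-plane. It moves with velocity $\lambda$ and reaches the real axis at $t=0$. Put $z=i(x-x_*)$ and substitute $r=r_*(t)+\Phi(z)$ into (1.3), neglecting the variation of $s$. The leading terms are
$$
\dot r_*+\gamma\Phi\Phi'=\frac{\epsilon^2}{8c_0}\Phi''' .
$$
For $\epsilon=0$ we need $\Phi=-K\sqrt z$, hence $\dot r_*=-\gamma K^2/2$. Integration gives
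$$
\epsilon^2\Phi''=4c_0\gamma(\Phi^2-K^2z). \tag{2.1}
$$
By (1.10), $\Phi=\delta A\,\Omega(Bz/\delta^2)$ solves (2.1) exactly. Since $A\sqrt{B/6}=K$, it behaves like $-K\sqrt z$ at infinity in the half-plane $\mathrm{Re}\,z\ge0$.

The edge of the strip will lie at a distance of order $\tau^2$ from $x_*$. The Painlevé profile, whose width is $\delta^2$, therefore appears on the edge at $\tau\sim\delta$. On the real axis it is seen only at $\tau\sim\delta^2$. For this reason we estimate the error on the edge.

## 3. The Dispersionless Solution in the Complex Strip

With distances measured on $\mathbb C/2\pi\mathbb Z$, put
$$
d=|x-x_*|^{1/2},\qquad\bar d=|x-\overline{x_*}|^{1/2},\qquad D=\min(d,\bar d).
$$
We write $f=\mathcal O(m)$ if $|\partial_x^jf|\le C_j\,m\,D^{-2j}$ for all $j\ge0$. Here and in the symbols $\lesssim$, $\asymp$, the constants do not depend on $x,t,\epsilon$.

**Proposition 3.1.** *Assume (G). There are $\tau_0,\varrho>0$ and an analytic curve $x_*=ic_0\tau+O(\tau^{3/2})$, $0<\tau\le\tau_0$, such that $u^0$ is holomorphic for $|\mathrm{Im}\,x|<h_*\equiv\mathrm{Im}\,x_*$. At $x_*$ it has a limit $u_*=(r_*,s_*)$, and*
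$$
r_*=r_c+O(\tau),\qquad s_*=s_c+O(\tau^{1/2}),\qquad\dot x_*=\lambda_*\equiv\lambda(u_*).
$$
*For $\varrho\le|\mathrm{Re}\,x|\le\pi$ all derivatives of $u^0$ are bounded. For $|\mathrm{Re}\,x|\le\varrho$ we have $|r^0_x|\asymp1/d$, and if in addition $\mathrm{Im}\,x\ge0$, then*
$$
r^0=r_*-K\sqrt z+\mathcal O(d\bar d),\qquad s^0=s_*-\bar K\big(\sqrt{2h_*-z}-\sqrt{2h_*}\big)+\mathcal O(d^2). \tag{3.1}
$$

The proof is in Appendix A. By symmetry, in the whole strip,
$$
u^0_x=\mathcal O(1/D),\qquad|r_x^0|\lesssim 1/d,\qquad|s^0_x|\lesssim1/\bar d,\qquad|\lambda(u^0)-\lambda_*|\lesssim d. \tag{3.2}
$$
For $\tau>\tau_0$ we set $d=\bar d=D=1$.

**Lemma 3.2.** *Under (G) and (S), $h_*-h\asymp\tau^2$, $\gamma\ne0$, and $|\arg\gamma K|\le\pi/4$.*

*Proof.* Let $b=h_*-h$. Since $r_x^0$ is unbounded at $x_*$, we have $0<b<h_*$, so $b\to0$ as $t\to0$. By (1.9),
$$
-\dot b\le\mathrm{Im}(\lambda-\lambda_*)-\nu\tau\qquad\text{on the line }\ \mathrm{Re}\,z=b. \tag{3.3}
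$$
At $z=b$ this gives $-\dot b\le C\sqrt b-\nu\tau$, hence $\sqrt b\le C\tau/2$. It also shows that $b/\tau^2$ increases with $t$ whenever it is below $\nu^2/C^2$. Thus $b\asymp\tau^2$.

Now fix a real $\chi$ and take $z=b(1+i\chi)$. By (3.1) and (1.7),
$$
\mathrm{Im}(\lambda-\lambda_*)=\sqrt b\;\mathrm{Re}\big(\gamma K\sqrt{1+i\chi}\big)+O(\tau^{3/2}).
$$
If the real part here were nonpositive, (3.3) would give $\dot b>0$ for all small $\tau$, which is impossible. So it is positive for every $\chi$. Lemma 3.2 is proved.

## 4. Approximate Solution Near the Branch Point

*Time shift.* We have to go beyond $t=0$, where $u^0$ is not available. Fix $L\in(L_0,L_*)$ and put
$$
\ell=L\delta^2,\qquad t_1=-(L-L_0)\delta^2.
$$
We will approximate the function $u(x,t+\ell)$ for $t_0-\ell\le t\le t_1$. By continuity, (S) extends a little to the left of $t_0$, with a smaller $\nu$. Let $\Sigma$ be the region $|\mathrm{Im}\,x|\le h_\epsilon(t)$, where
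$$
h_\epsilon=h\quad\text{for }t\le-\delta,\qquad h_\epsilon=h-\tfrac12c_0(L-L_0)\delta^2\quad\text{for }-\delta<t\le t_1.
$$
By Lemma 3.2, $h_\epsilon>0$, and $D\gtrsim\sigma$ in $\Sigma$. All our approximate solutions will be periodic, symmetric, holomorphic in $x$ inside $\Sigma$, and smooth up to its edges.

*Change of variable.* The periodic function
$$
\zeta=1-e^{-z}=z+O(z^2)
$$
satisfies $\mathrm{Re}\,\zeta>0$ and $|\zeta|\asymp d^2$ in the strip. Let $\Pi$ denote the Taylor polynomial of degree two in $\ell$ at $\ell=0$. Define
$$
\hat u=\Pi\,u^0(x,t+\ell),\qquad\varphi=\Pi\big(-K\sqrt{\zeta-c_0\ell}\,\big),\qquad\Phi=\delta A\,\Omega\Big(B\,\frac{\zeta-c_0\ell}{\delta^2}\Big),
$$
$$
W=\Phi-\varphi,\qquad Z=-\frac{\epsilon^2}{16c_0^2}\Phi_{xx}.
$$
Since $L<L_*$, $\Phi$ has no poles for $\mathrm{Re}\,\zeta\ge0$. By (1.8) and Cauchy's estimates,
$$
|\Phi|\lesssim d,\qquad|W|\lesssim\delta^5d^{-4},\qquad|Z|\lesssim\delta^5d^{-3}, \tag{4.1}
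$$
and each $x$-derivative of these functions costs a factor $d^{-2}$. They depend on $x$ and $t$ only through $x-x_*(t)$. We set
$$
u^1=\hat u+\kappa(t)\,(W+Z^*,\ W^*+Z), \tag{4.2}
$$
where $\kappa$ is smooth, $\kappa=0$ for $\tau\ge\tau_0$, and $\kappa=1$ for $\tau\le\tau_0/2$. The residual of a pair $(r,s)$ is defined as
$$
(F,G)=(r_t+\lambda r_x-iN,\ s_t+\mu s_x+iN).
$$

**Proposition 4.1.** *In $\Sigma$, $u^1-u^0=\mathcal O(\delta^2/D)$, and the residual of $u^1$ is $\mathcal O(\delta^5\tau^{-1/2}D^{-4})$.*

*Proof.* The first statement follows from (1.4), (3.2), and (4.1). The second is clear for $\tau\ge\tau_0/2$, where $D\asymp1$. By symmetry it remains to consider $\tau\le\tau_0/2$ and $\mathrm{Im}\,x\ge0$, where $D=d$. Put
$$
\eta=(\delta/d)^5,\qquad\theta=d/\bar d\lesssim d\,\tau^{-1/2}.
$$
We will show that $F,G=\mathcal O(\eta\theta)$. Observe that $\bar d^2\asymp d^2+\tau\lesssim d$, so that $d\le\bar d\lesssim\theta$.

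We compute the time derivatives of $u^0$ from (1.4) and (3.1), using $\lambda=-ic_0+\mathcal O(\bar d)$ and $\zeta_x=i+\mathcal O(d^2)$. For $j=1,2$,
$$
\partial_t^jr^0=(-c_0\partial_\zeta)^j(-K\sqrt\zeta)+\mathcal O(\bar d\,d^{1-2j}),\qquad\partial_t^js^0=\mathcal O(\theta d^{1-2j}).
$$
Since $\ell\lesssim d^2$, this gives
$$
\hat r=r_*+\varphi+\mathcal O(d\bar d),\qquad\hat s=s_*+\mathcal O(\theta d),\qquad\varphi=\mathcal O(d). \tag{4.3}
$$
These estimates may also be differentiated in $\ell\in[0,L\delta^2]$, at the cost $d^{-2}$ for each derivative.

For $u=u_*+(f,0)+e$, with $f=\mathcal O(d)$ and $e=(e_1,e_2)=\mathcal O(\theta d)$, write
$$
(\lambda(u)-\lambda_*)r_x=-i\gamma ff_x+\mathcal E(f,e),
$$
$$
\mathcal E(f,e)=(\lambda(u)-\lambda_*+i\gamma f)f_x+(\lambda(u)-\lambda_*)e_{1x}.
$$
Since $\lambda_r(u)=-i\gamma+\mathcal O(\bar d)$, we have $\mathcal E=\mathcal O(\theta)$. For the same reason, if $f$ changes by $\mathcal O(\eta d)$ and $e$ by $\mathcal O(\eta\theta d)$, then $\mathcal E$ changes by $\mathcal O(\eta\theta)$.

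Consider first $\hat u$. Because $u^0(x,t+\ell)$ solves (1.4), $\Pi$ annihilates $\hat r_t+\lambda(\hat u)\hat r_x$. Also, $\hat r_t+\lambda_*\hat r_x$ is quadratic in $\ell$, and $\Pi(\varphi\varphi_x)=K^2\zeta_x/2$. Taylor's formula, with $(\ell/d^2)^3\lesssim\eta$, now gives
$$
\hat r_t+\lambda(\hat u)\hat r_x=(1-\Pi)\big[(\lambda(\hat u)-\lambda_*)\hat r_x\big]=-i\gamma\big(\varphi\varphi_x-\tfrac12K^2\zeta_x\big)+\mathcal O(\eta\theta). \tag{4.4}
$$
In the same way,
$$
\hat s_t+\mu(\hat u)\hat s_x=(1-\Pi)\big[(\mu(\hat u)-\mu(u^0))\hat s_x\big]=\mathcal O(\eta\theta). \tag{4.5}
$$

The passage from $\hat u$ to $u^1$ replaces $f=\varphi$ by $\Phi=\varphi+\mathcal O(\eta d)$, and it changes $e$ by $(Z^*,W^*+Z)=\mathcal O(\eta\theta d)$. The operator $\partial_t+\lambda_*\partial_x$ annihilates $W$ and sends $Z^*$ to $\mathcal O(\delta^5\bar d^{-5})=\mathcal O(\eta\theta)$. Hence
$$
F=-i\gamma\big(\Phi\Phi_x-\tfrac12K^2\zeta_x\big)-iN+\mathcal O(\eta\theta).
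$$
By (1.3), $N=\epsilon^2Q_{xxx}/(4c)+\mathcal O(\epsilon^2d^{-4})$. Moreover, $\Phi_{xxx}=-\zeta_x\Phi_{\zeta\zeta\zeta}+\mathcal O(d^{-3})$. Using the derivative of (2.1), we obtain
$$
N=\frac{\epsilon^2}{8c_0}\Phi_{xxx}+\mathcal O(\eta\theta)=-\gamma\big(\Phi\Phi_x-\tfrac12K^2\zeta_x\big)+\mathcal O(\eta\theta). \tag{4.6}
$$
Thus $F=\mathcal O(\eta\theta)$.

Finally, by (4.5),
$$
G=(\mu(u^1)-\mu(\hat u))\hat s_x+(\mu(u^1)-\overline{\lambda_*})W^*_x+(\mu(u^1)-\lambda_*)Z_x+iN+\mathcal O(\eta\theta).
$$
The first term is $\mathcal O(\eta d/\bar d)$ and the second is $\mathcal O(\delta^5\bar d^{-5})$. The third equals $2ic_0Z_x+\mathcal O(\eta\bar d)$, and by (4.6) it cancels $iN$ up to $\mathcal O(\eta\theta)$. Proposition 4.1 is proved.

## 5. Higher Order Corrections

The energy inequality will lose a large power of $\sigma/\delta$. To compensate, we improve $u^1$ for $t\le-\delta$. Consider the linearization of (1.4) at $u^0$,
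$$
R_t+\lambda R_x+r^0_x(\lambda_rR+\lambda_sS)=F,\qquad S=R^*. \tag{5.1}
$$

**Lemma 5.1.** *Let $m(t)>0$ be nondecreasing. Assume that $F=\mathcal O(mD^{-4})$ in $\Sigma\cap\{t\le-\delta\}$, and that the value of $R$ at $t=t_0-\ell$ is $\mathcal O(m)$. Then (5.1) has a solution in this region, and $R=\mathcal O(mD^{-3})$.*

*Proof.* By (1.9) and its reflection, the complex characteristics $\dot x=\lambda$ and $\dot x=\mu$ stay in the strip when followed backward in time. Successive approximations along them give the solution. For $\tau\ge\tau_0$ the coefficients and their derivatives are bounded, and the estimate is immediate.

Let $-\tau_0\le t'\le t$. Primes will denote values at time $t'$ on the $\lambda$-characteristic through $(x,t)$. By (3.2), $d$ and $\bar d^2$ are Lipschitz along this curve. Furthermore $d'\gtrsim|t'|\ge t-t'$. The quantity $\mathrm{Im}(x-\overline{x_*})$ is positive and, if $\tau_0$ is small, decreases along the curve at a rate bounded away from zero. Hence $\bar d'^2\gtrsim t-t'$. Together these facts give
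$$
d'\asymp d+(t-t'),\qquad\bar d'^2\asymp\bar d^2+(t-t').
$$
Considering separately $D'=d'$ and $D'=\bar d'$, we obtain
$$
D'\gtrsim D,\qquad\frac{d'}d\lesssim\Big(\frac{D'}D\Big)^2,\qquad\int_{-\tau_0}^t\frac{d'}{D'^4}\,dt'\lesssim D^{-2}. \tag{5.2}
$$

We use induction on $j$. The function $R_j=\partial_x^jR$ satisfies
$$
(\partial_t+\lambda\partial_x)R_j+\big((j+1)\lambda_x-\lambda_ss^0_x\big)R_j=-\lambda_sr_x^0R_j^*+O(mD^{-4-2j}).
$$
Along the characteristic, $\int|s_x^0|\,dt'$ is bounded and $\frac{d}{dt}r^0_x=-\lambda_xr^0_x$. For small $\tau_0$ the curve stays either in $|\mathrm{Re}\,x|\le\varrho$, where $|r^0_x|\asymp1/d$, or in $|\mathrm{Re}\,x|\ge\varrho/2$, where $d\asymp1$. In both cases the integrating factor from $t'$ to $t$ is $O((d'/d)^{j+1})$.

Let $\mathcal N(t)=\sup_xD^{2j+2}d\,|R_j|$, so that $|R_j^*|\le\mathcal N D^{-2j-2}/\bar d$. Integrating the equation and using (5.2), we get
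$$
\mathcal N(t)\lesssim m(t)+\int_{-\tau_0}^t\frac{\mathcal N(t')}{\sqrt{t-t'}}\,dt'.
$$
After one iteration, Gronwall's lemma gives $\mathcal N\lesssim m$. Lemma 5.1 is proved.

**Proposition 5.2.** *Put $m_n=\delta^5\tau^{-1/2}(\delta/\sigma)^{2n-2}$. For every $n\ge2$ there is $u^n$ in $\Sigma\cap\{t\le-\delta\}$, with residual $\mathcal O(m_nD^{-4})$, such that*
$$
u^n(x,t_0-\ell)=u^0(x,t_0),\qquad u^n-u^1=\mathcal O(m_1D^{-3}). \tag{5.3}
$$
*In particular, $u^n-u^1=\mathcal O(\delta^{5/2}/D)$. The constants depend on $n$.*

*Proof.* Given $u^n$, $n\ge1$, with residual $(F_n,F_n^*)$, put $u^{n+1}=u^n+(R,R^*)$, where $R$ solves (5.1) with $F=-F_n$. Choose the initial value of $R$ so that the first equation in (5.3) holds. This value is $\mathcal O(\ell^3)$ for $n=1$ and zero afterwards. By Lemma 5.1, $R=\mathcal O(m_nD^{-3})$.

Both $u^n$ and $u^{n+1}$ are $u^0+\mathcal O(\delta^2/D)$. Hence the first order terms not accounted for by (5.1) are $\mathcal O(\delta^2D^{-3}\cdot m_nD^{-3})$. The change in $N$ is $\mathcal O(\epsilon^2D^{-6}\cdot m_nD^{-3})$. Both are $\mathcal O(m_{n+1}D^{-4})$, which proves the proposition.

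## 6. Well-Posedness in the Shrinking Strip

*Extended system.* By (1.3), the vector $U=(Q,v,y)$ satisfies
$$
\begin{aligned}
&Q_t+vQ_x+cv_x=0,\\
&v_t+vv_x-cQ_x-yy_x+\tfrac\epsilon2y_{xx}=0,\\
&y_t+vy_x+yv_x-\tfrac\epsilon2v_{xx}=0.
\end{aligned}\tag{6.1}
$$
We write this as $U_t+\mathcal A(U)U_x+\epsilon JU_{xx}=0$, where $J$ is a constant real antisymmetric matrix. In the orthonormal coordinates $(r/\sqrt2,s/\sqrt2,y)$,
$$
\mathcal A(U)=\mathrm{diag}(\lambda,\mu,v)+O(|y|). \tag{6.2}
$$
To an approximate solution $\tilde u$ with residual $(F,G)$ we attach the vector $\tilde U$, with $\tilde y=-\epsilon\tilde Q_x/(2\tilde c)$. Its residual in (6.1) is
$$
\mathbf F=\Big(\frac{F+G}2,\ \frac{F-G}{2i},\ -\frac\epsilon4\Big(\frac{F+G}{\tilde c}\Big)_x\Big). \tag{6.3}
$$

*Norms.* We restrict all functions to the line $x=\chi+ih_\epsilon(t)$. For $f=\sum f_ke^{ik\chi}$ put
$$
\|f\|_a^2=\sigma^{-2}\sum_k(1+\sigma^4k^2)^a|f_k|^2,\qquad[f]=\sum_k|k||f_k|,\qquad Pf=\sum_{k\le0}f_ke^{ik\chi}.
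$$
Up to a constant factor, $\|\cdot\|_a$ is the $H^a$ norm in the variable $\chi/\sigma^2$. The usual product and composition estimates therefore hold uniformly in $\sigma$, and
$$
\sum_k|f_k|+\sigma^2[f]\lesssim\|f\|_2 .
$$
If $f=f^*$, then $|f_k|\le|f_{-k}|$ for $k>0$, so that $\|f\|_a\le\sqrt2\,\|Pf\|_a$.

**Lemma 6.1.** *Let $\mathcal B(\chi)$ be a matrix function and $\phi=|\partial_\chi|^{1/2}Pf$. Then*
$$
\big|\mathrm{Re}\langle\mathcal Bf_\chi,Pf\rangle-\mathrm{Im}\langle\mathcal B\phi,\phi\rangle\big|\le[\mathcal B]\,\|f\|^2_{L^2}.
$$

*Proof.* With normalized measure, the first scalar product is $\sum_{k\le0}\sum_{k'}ik'\,\mathcal B_{k-k'}f_{k'}\cdot\overline{f_k}$. Replace the factor $k'$ by $-|kk'|^{1/2}$ if $k'\le0$, and by $0$ if $k'>0$. This changes it by at most $|k-k'|$, and the sum becomes $-i\langle\mathcal B\phi,\phi\rangle$. Young's inequality finishes the proof.

**Proposition 6.2.** *Assume that*
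$$
|\partial_x^j(\tilde u-u^0)|\le M_1\delta^2D^{-1-2j},\qquad0\le j\le4. \tag{6.4}
$$
*Let $U$ come from a symmetric solution to (1.3), holomorphic in $\Sigma$ and smooth up to its edges. Put $w=U-\tilde U$ and $E=\|Pw\|_2$. There is $C_*$, depending on $\tilde u$ only through $M_1$, such that for small $\epsilon$, $t\ne-\delta$, and $E\le\delta$,*
$$
\dot E\le C_*\sigma^{-1}E+\|\mathbf F\|_2. \tag{6.5}
$$

*Proof.* On the moving line, with $\mathcal B=\mathcal A(U)-i\dot h$,
$$
w_t+\mathcal Bw_\chi+\epsilon Jw_{\chi\chi}=-(\mathcal A(U)-\mathcal A(\tilde U))\tilde U_\chi-\mathbf F. \tag{6.6}
$$

We first estimate the coefficients. By (3.2) and (6.4), the $j$-th derivatives of $\tilde U$ and $\mathcal A(\tilde U)$ are $O(D^{1-2j})$ for $1\le j\le3$. On the line, $D^2\gtrsim\sigma^2+|\chi-\mathrm{Re}\,x_*|$. The $k$-th Fourier coefficient of $\partial_\chi\mathcal A(\tilde U)$ is therefore $O(|k|^{-1/2})$: split the integral at the distance $1/|k|$ from $\mathrm{Re}\,x_*$, and integrate by parts outside. Two integrations by parts show that it is also $O(\sigma^{-3}k^{-2})$. Hence $[\mathcal A(\tilde U)]\lesssim\sigma^{-1}$. Since $\|\mathcal A(U)-\mathcal A(\tilde U)\|_2\lesssim E\le\sigma$, we get $[\mathcal B]\lesssim\sigma^{-1}$ as well.

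Next we bound the imaginary part of $\mathcal B$. On our line, $U$ differs by $O(\delta)$ from the value of $(Q^0,v^0,0)$ at $\chi+ih(t)$. For small $\tau$ the quantity $\mathrm{Im}(\mu-\lambda)=2\,\mathrm{Re}\,c$ is bounded away from zero, and always $v=(\lambda+\mu)/2$. Thus (1.9) and (6.2) give, with some $\nu_1>0$,
$$
\frac{\mathcal B-\mathcal B^\dagger}{2i}\ge\mathrm{diag}(\nu\tau-C_1\delta,\ 2\nu_1,\ \nu_1).
$$

Apply $\Lambda=1-\sigma^4\partial_\chi^2$ to (6.6), and take the real part of the scalar product with $\sigma^{-2}P\Lambda w$. The term with $J$ drops out. The commutator of $\Lambda$ with $\mathcal B$, the first term on the right, and the time dependence of $\sigma$ each contribute $O(E^2/\sigma)$. Put $\mathcal D(f)=\||\sigma^2\partial_\chi|^{1/2}Pf\|_2^2$. By Lemma 6.1,
$$
E\dot E+\sigma^{-2}\Big(\tfrac12(\nu\tau-C_1\delta)\mathcal D(w^r)+\nu_1\mathcal D(w^s)+\nu_1\mathcal D(w^y)\Big)\le\frac C\sigma E^2+E\|\mathbf F\|_2, \tag{6.7}
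$$
where $w^r=r-\tilde r$, and so on. If $\nu\tau\ge C_1\delta$, this proves (6.5).

Otherwise $\sigma\asymp\delta$, and we use the relation between $y$ and $Q$. Let $q=\log(\rho/\tilde\rho)$. Then $q=q^*$ and $w^y=-\frac\epsilon2q_\chi$. By the composition estimates, $\|q\|_2\lesssim E$ and $\|w^Q\|_3\lesssim\|q\|_3$. Since $\epsilon^2\sigma^{-4}\asymp\delta$, it follows that
$$
\delta\|w^Q\|_3^2\lesssim\mathcal D(w^y)+\delta E^2 .
$$
Now $w^r=2w^Q-w^s$ and $\mathcal D(w^Q)\le E\|w^Q\|_3$. Therefore, for small $\epsilon$,
$$
C_1\delta\,\mathcal D(w^r)\le\nu_1\mathcal D(w^s)+\nu_1\mathcal D(w^y)+C\delta E^2 .
$$
Substituting this into (6.7), we again obtain (6.5). Proposition 6.2 is proved.

*Remark.* The last step reflects the fact that dispersion lowers the growth rate of the $k$-th mode from $c|k|$ to about $c|k|-\epsilon^2|k|^3/(8c)$. This is what allows any $L<L_*$.

## 7. Proof of the Main Theorem

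*Continuation.* Fix $\epsilon$, and remove from $\psi$ a factor $e^{ik_0x}$, $k_0\in\mathbb R$, to make it periodic. The linear Schrödinger group is unitary on the algebra of holomorphic functions in a fixed strip with $H^3$ boundary values. The map $\psi\mapsto g(\psi\psi^*)\psi$ is locally Lipschitz on this algebra while $\psi\psi^*$ takes values in $\mathcal G$. Hence (1.1) is locally solvable in a fixed strip, and higher regularity persists. The time of existence depends only on $\epsilon$, the norm, and the distance from the values of $\psi\psi^*$ to $\partial\mathcal G$.

Since $\epsilon\psi_x/\psi=iv-y$, these quantities are controlled while $E\le\delta$. Moreover, $h_\epsilon$ is decreasing: (1.9) gives $\dot h<\mathrm{Im}\,v^0$ on the edge, and $\mathrm{Im}\,v^0$ has zero mean there. Thus $u(x,t+\ell)$ can be continued in $\Sigma$ as long as $E\le\delta$.

*The interval $t\le-\delta$.* Choose $M_1$ so that $u^1$ satisfies (6.4) with $M_1/2$. Let $C_*$ be the constant corresponding to $M_1$, and fix $n$ with $2n-2\ge C_*$. By Proposition 5.2, $\tilde u=u^n$ satisfies (6.4) for small $\epsilon$, and $E(t_0-\ell)=0$.

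A function $\mathcal O(D^{-p})$ with $p>1$ has norm $\|\cdot\|_2\lesssim\sigma^{-p}$. Hence, by (6.3),
$$
\|\mathbf F\|_2\lesssim m_n\sigma^{-4}\lesssim\delta^{1/2}(\delta/\sigma)^{C_*+9/2}.
$$
By (6.5),
$$
E(t)\lesssim\int_\delta^\infty\Big(\frac{\sigma'}\delta\Big)^{C_*}\delta^{1/2}\Big(\frac\delta{\sigma'}\Big)^{C_*+9/2}d\sigma'\lesssim\delta^{3/2}.
$$
This is smaller than $\delta$, so the solution reaches $t=-\delta$.

*The interval $-\delta\le t\le t_1$.* Now we take $\tilde u=u^1$. By (5.3), this changes $E$ by $O(\delta^{3/2})$. Lowering the line from $h$ to $h_\epsilon$ does not increase $E$. On this interval $\int\sigma^{-1}dt\le1$, and $\|\mathbf F\|_2\lesssim\delta\tau^{-1/2}$ by Proposition 4.1. Hence
$$
E(t)\lesssim\delta^{3/2}+\delta\int_0^\delta\tau^{-1/2}d\tau\lesssim\delta^{3/2}.
$$
Since $t_1+\ell=L_0\delta^2$, part (i) is proved.

*Asymptotics.* By the maximum principle and (5.3), for real $x$,
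$$
u(x,t+\ell)=u^1(x,t)+O(\delta^{3/2}),\qquad t_0-\ell\le t\le t_1. \tag{7.1}
$$
Part (ii) follows, because $u^1-u^0=O(\delta)$ and $|u^0_t|\lesssim\tau^{-1/2}$ on the real axis.

If $|x|+\tau\lesssim\delta^2$, then $d=\bar d\asymp\delta$. By (4.1)–(4.3) and Proposition 3.1,
$$
r^1=r_c+\Phi+O(\delta^2),\qquad\zeta-c_0\ell=ix-c_0(t+\ell)+O(\delta^3).
$$
Together with (7.1) this gives (1.11). Theorem 1.1 is proved.

## Appendix A. Proof of Proposition 3.1

Away from $x=0$ the statement follows from (G). Put $p=r-r_c$, $q=s-s_c$, $\omega=ix-c_0t$, and $\omega^*=-ix-c_0t$. By reality, $T_s(u_c)=0$. The compatibility condition for (1.5), $(\lambda-\mu)T_{rs}=\mu_sT_r-\lambda_rT_s$, gives $T_{rs}(u_c)=0$. Hence, with $O_3$ denoting terms of order at least three in $p,q$,
$$
\omega=p^2/K^2+O_3,\qquad\omega^*=q^2/\bar K^2+O_3. \tag{A.1}
$$
For real $x$ this gives (1.6). Also, by (1.5),
$$
r_x=\frac1{(\mu-\lambda)T_r},\qquad s_x=\frac1{(\lambda-\mu)T_s}. \tag{A.2}
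$$
We invert (A.1) in two overlapping regions.

*Away from the branch points.* Let $\varsigma^2=|\omega|+|\omega^*|$ be small. Assume that $\omega$ and $\omega^*$ both have modulus greater than $\varsigma^2/100$ and argument in $(-3\pi/4,3\pi/4)$. After scaling $p,q$ by $\varsigma$, system (A.1) is an $O(\varsigma)$ perturbation of a nondegenerate one. It has the holomorphic solution
$$
p=-K\sqrt\omega+O(\varsigma^2),\qquad q=-\bar K\sqrt{\omega^*}+O(\varsigma^2),
$$
which continues $u^0$ by local uniqueness.

*Near the upper branch point.* Let $|\omega|<c_0\tau/2$, and put $(p,q)=\sqrt\tau\,(p',q')$. The equation $\omega+\omega^*=2c_0\tau$ determines $q'$ as a holomorphic function of $(p',\sqrt\tau)$ for $|p'/K|^2<c_0$, close to $-\bar K(2c_0-p'^2/K^2)^{1/2}$. Then $\omega/\tau=p'^2/K^2+O(\sqrt\tau)$.

This function of $p'$ has exactly one critical point, which is nondegenerate. The point and the critical value are analytic in $\sqrt\tau$ and are $O(\sqrt\tau)$. They define $u_*$ and $x_*$, with the stated bounds. Factoring out the double zero, we obtain
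$$
r-r_*=-K\sqrt z\,\big(1+O(\sqrt\tau)\big),\qquad q=-\bar K\sqrt{\omega^*}+O(\tau),
$$
with errors holomorphic in $\sqrt z$. By local uniqueness, this agrees with the previous solution on the overlap. Along the curve $u_*(t)$ we have $T_r=0$, so (1.5) gives $\dot x_*=\lambda_*$.

Near the origin, the two regions cover a disk of radius $\asymp d^2$ around each point of the upper half of the strip. On these disks, the above formulae and (A.2) give
$$
r_x=\partial_x(-K\sqrt z)\,(1+O(\bar d)),\qquad s_x=\partial_x(-\bar K\sqrt{2h_*-z})\,(1+O(\bar d)).
$$
Integration from $x_*$ and Cauchy's estimates give (3.1). The bound $|r_x|\asymp1/d$ in the lower half of the strip is the reflection of $|s_x|\asymp1/\bar d$. Proposition 3.1 is proved.

## Appendix B. Proof of Theorem 1.2

*Proof of (a).* Let $\gamma_0=\min(2\gamma-1,1)>0$. For real $\chi$ put $w=\sqrt{i\chi}$ and $V=\sqrt{1+w^2}-1$. We claim that
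$$
\mathrm{Re}\,K\big[(\gamma-\gamma_0)w-(1-\gamma)V\big]\ge0. \tag{B.1}
$$
By conjugation we may take $\chi>0$. If $\gamma\le1$, the bracket is $(1-\gamma)(w-V)$. The identity $2/(w-V)=1+w^{-1}+\sqrt{1+w^{-2}}$ shows that $0\le\arg(w-V)\le\pi/4$. If $\gamma>1$, the bracket is $(\gamma-1)(w+V)$. Here $|V|\le|w|$ and $\pi/4\le\arg V\le\pi/2$, so that $\pi/4\le\arg(w+V)\le3\pi/8$. In both cases (B.1) follows.

Take $h=h_*-\vartheta^2\tau^2$ with $0<\vartheta\le1$, and let $z=\vartheta^2\tau^2+i\chi$. By (3.1) and (1.7),
$$
\mathrm{Im}(\lambda-\lambda_*)=\mathrm{Re}\,K\big[\gamma\sqrt z-(1-\gamma)(\sqrt{2h_*+i\chi}-\sqrt{2h_*})\big]+O(d\bar d).
$$
Since $|\arg K|<\pi/4$, we have $\mathrm{Re}\,K\sqrt z\ge\mathrm{Re}\,K\sqrt{i\chi}$ and $\mathrm{Re}\,K\sqrt z\gtrsim d$. Applying (B.1) to $\chi/(2h_*)$, we get for small $\chi$ and $\tau$,
$$
\mathrm{Im}(\lambda-\lambda_*)\ge\gamma_0\,\mathrm{Re}\,K\sqrt z-O(d\bar d)\ge m_0d\ge m_0\vartheta\tau,
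$$
where $m_0>0$ does not depend on $\vartheta$. For $\chi$ away from $0$ the left side tends uniformly to $c_0-c>0$. Finally, $\dot h=\mathrm{Im}\,\lambda_*+2\vartheta^2\tau$ and $\mathrm{Im}\,\mu>\mathrm{Im}\,\lambda$. Thus (1.9) holds if $2\vartheta<m_0$.

*Proof of (c).* Let $\Upsilon(\xi)=\sum_{n\ge1}n^{n-1}\xi^n/n!$ be the solution to $\Upsilon e^{-\Upsilon}=\xi$. It is continuous on the disk $|\xi|\le1/e$, and its only singular point there is $\xi=1/e$, where $\Upsilon=1-\sqrt{2(1-e\xi)}+\cdots$.

We count time from the initial moment. Here $Q=c=\rho$, $\lambda=-ir$, and $r=1+ae^{-ix}$ at $t=0$. Hence
$$
r^0=1+t^{-1}\Upsilon(ate^{t-ix}),\qquad T=\frac{\log\big((r-1)(s-1)/a^2\big)}{r+s}.
$$
This gives (G) with the stated constants.

Since $a<e^{-2}$, we have $t_c>1$. Take $0<\vartheta<t_c-1$ and put
$$
w=\frac{(1+\vartheta)t}{t_c+\vartheta t},\qquad h=\log\frac w{at}-w-t .
$$
For $\mathrm{Im}\,x\le h$ we have $|r^0-1|\le w/t<1$. Therefore $\mathrm{Re}\,\rho>0$ and $\mathrm{Im}\,\mu>\mathrm{Im}\,\lambda$ in the strip, and
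$$
\mathrm{Im}\,\lambda-\dot h\ge-1-\frac wt-\dot h=\frac{\vartheta(t_c-t)}{(t_c+\vartheta t)^2}.
$$
In particular $h$ decreases to $h(t_c)=0$. Thus (S) holds, with $\mathcal G$ the right half-plane.

*Proof of (b).* We use Lewy's complex characteristic coordinates [Lew]. Given a periodic holomorphic function $R$, evaluate $\lambda,\mu$ at $(R(\alpha),R^*(\beta))$, and consider the linear system
$$
X_\beta=\lambda T_\beta,\qquad X_\alpha=\mu T_\alpha. \tag{B.2}
$$
On $\alpha=\beta$ we prescribe $X-\alpha$ and $T$, periodic and real on the real axis. For the unknowns $X-\lambda T$ and $X-\mu T$ this is a Volterra system on the segment $[\alpha,\beta]$. So it has a unique holomorphic solution on any set
$$
|\mathrm{Im}\,\alpha|<H,\qquad|\mathrm{Im}\,\beta|<H,\qquad|\alpha-\beta|<H' \tag{B.3}
$$
on which $\lambda,\mu$ are holomorphic and distinct. The solution depends continuously on $R$. Where $T_\alpha T_\beta\ne0$, the formulae $x=X$, $t=T$, $r=R(\alpha)$, $s=R^*(\beta)$ define a solution to (1.4), and $\beta=\bar\alpha$ gives its real points.

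Consider a closed annulus going around the $\alpha$-cylinder and bounded by two level curves of $T(\alpha,\bar\alpha)$. Call it *critical* if the only critical point of $T$ on it is a nondegenerate saddle $\alpha_c$, forming a corner of the curve of the higher level. Along the level curves $X$ is strictly monotone. Hence a critical annulus with $R'(\alpha_c)\ne0$ gives a solution satisfying (G). A critical annulus survives small perturbations of $T$, by the Morse lemma near $\alpha_c$ and the implicit function theorem elsewhere.

We first construct one solution. Choose $Q_1$ at which $dc/dQ>0$, that is, $\gamma>1/2$. Let $c_1=c(Q_1)$ and $R=Q_1+ae^{-i\alpha}$. For $a=0$, the equation
$$
iX-c_1T=i\alpha+e^{-i\alpha}-1
$$
and its reflection define a solution to (B.2). Its inverse is $e^{-i\alpha}=\Upsilon(e^{-1-ix+c_1t})$, and the image of $-1\le t\le0$ is a critical annulus. On the curve $T=0$, the function $\mathrm{Re}\,e^{-i\alpha}$ has a strict maximum at the corner, with nonzero one-sided derivatives. This persists for small $a>0$, with the same data on the diagonal, and then $K=\sqrt2\,a(1+o(1))$. We obtain a solution $u^0$ satisfying the hypotheses of (a), with $|\arg K|<\pi/8$.

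Now take $t_0$ close to $0$ and $h$ as in the proof of (a), and let $h(t_0)<H<h_*(t_0)$. Apply (B.2) with $R=r^0(\cdot,t_0)$, and with $X=\alpha$, $T=t_0$ on the diagonal. By (S), the feet $(\alpha,\beta)$ of the two backward characteristics through the points of $\{|\mathrm{Im}\,x|\le h(t)\}$ stay in a compact part of (B.3), modulo periods, with $H'=O(|t_0|)$. The map to the feet inverts $(X,T)$ near $t=t_0$, and hence everywhere by analytic continuation. It extends continuously to $(0,0)$, because $R(\alpha)=r^0(x,t)$ and, by (3.1), $R$ is univalent for small $|\mathrm{Re}\,\alpha|$. So the feet of the real points fill a critical annulus.

Perturb $R$ slightly in the sup norm on $|\mathrm{Im}\,\alpha|<H$. The annulus persists, so (G) holds, with nearby $K$ and $\gamma$. The strict maximum of $c$ persists too, by (1.6) near the catastrophe and by continuity elsewhere. The constants in Appendix A and in the proof of (a) are uniform under the perturbation. Hence (a) provides a strip on a final time interval of fixed length $2\tau'$. On $[t_0,-\tau']$ the old $h$ still satisfies (1.9) with a smaller $\nu$, by compactness. On the overlap the two functions $h$ are $C^1$-close, so a partition of unity joins them and preserves (1.9), again with a smaller $\nu$. Theorem 1.2 is proved.
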